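\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wm}{{\wedge}^m}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Generic Hamiltonian systems have positive metric entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed symplectic manifold of dimension at least four, an open and dense set of $C^\infty$ Hamiltonians has positive metric entropy. For an interval of energies, the orbits whose transverse Lyapunov exponents are all nonzero fill a set of positive measure, and so do the KAM tori. Open sets of Hamiltonians with positive entropy also accumulate on every completely integrable system with compact energy levels. We adapt the scheme of OpenAI's recent work on the standard map to higher dimensions, where KAM tori do not confine the chaotic orbits.
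\end{abstract}

\maketitle

\section{Introduction}

The reader is assumed to know the basic notions of Hamiltonian dynamics and smooth ergodic theory. The less elementary facts that we use are recalled in Section~\ref{s:prelim}, and the last section lists what is left open.

Throughout, $(\Omega,\omega)$ is a symplectic manifold of dimension $2m+2\ge4$. An \emph{energy surface} of a Hamiltonian $H$ is a compact connected component of a level set that contains no critical point. We call it \emph{chaotic} if the points with $m$ positive and $m$ negative Lyapunov exponents have positive Liouville measure in it. By Pesin's theory \cite{Pe}, such a surface has positive metric entropy and an ergodic component of positive measure. We call it \emph{robustly chaotic} if the nearby energy surface of every Hamiltonian $C^5$-close to $H$ is chaotic. As one can add constants to $H$, this includes the neighboring levels of $H$ itself.

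Informally, we prove that in a typical Hamiltonian system both regular and chaotic motion occur with positive probability.

The regular half of this statement is KAM theory. Markus and Meyer \cite{MM} applied it near a minimum of $H$ to show that a generic Hamiltonian is not ergodic. Much less was known about the chaotic half, since horseshoes have zero measure. Berger and Turaev \cite{BT} found area-preserving maps with positive metric entropy that are $C^\infty$-close to the identity. Burago, Chen and Ivanov \cite{BCI} deduced that every completely integrable flow has $C^\infty$-small perturbations with positive metric entropy; see \cite{LLUZ} for a Riemannian version on the sphere. These examples rest on exact coincidences of invariant manifolds, which a typical perturbation destroys, and \cite{BCI} ends by asking what happens for a generic perturbation.

Density of examples does not decide this question. Metric entropy is upper semicontinuous, so it is generically positive only if it is positive on an \emph{open} dense set. In low regularity the answer is in fact negative: in the absence of uniform hyperbolicity, zero exponents are typical for $C^1$ area-preserving maps \cite{Bo} and for $C^2$ Hamiltonians with two degrees of freedom \cite{BD}. In the smooth category we prove the opposite.

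\begin{theorem}\label{t:generic}
Let $\Omega$ be a closed symplectic manifold of dimension at least four. There is an open and dense subset of $C^\infty(\Omega,\R)$ each element of which has a robustly chaotic energy surface. In particular, its flow has positive metric entropy with respect to the symplectic volume. The same surface carries a positive measure set of KAM tori.
\end{theorem}

This is derived from a result on nearly integrable systems. A \emph{Liouville torus} is an invariant torus near which $H$ has action-angle coordinates.

\begin{theorem}\label{t:local}
Let $\Omega$ be any symplectic manifold of dimension at least four. Let $M$ be an energy surface of a smooth Hamiltonian $H$ that has zero metric entropy and contains a Liouville torus $\mathcal T$. Then $M$ can be made robustly chaotic by a $C^\infty$-small perturbation of $H$ supported in an arbitrarily small neighborhood of $\mathcal T$.
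\end{theorem}

{\it Remark 1}. For a proper completely integrable Hamiltonian, almost every energy surface satisfies these hypotheses. Since the conclusion is open, the perturbation can be replaced by a real-analytic one that is $C^\infty$-small on a given compact set, whenever $\Omega$ and $H$ are analytic.

{\it Remark 2}. Compactness of $\Omega$ serves only to provide a minimum of $H$. Theorem~\ref{t:generic} holds equally for proper Hamiltonians that are bounded below, in the Whitney topology. It thus covers generic perturbations of $\frac12|p|^2$ on $T^*\T^{m+1}$. Except for the assertion on KAM tori, it also holds in $C^r$ for all $r\ge5$.

{\it Remark 3}. Theorem~\ref{t:generic} answers the question of \cite{BCI} for the entropy of the whole flow. The chaotic surfaces that it provides lie near a minimum of $H$. On a surface \emph{prescribed in advance}, we obtain an open set of perturbations accumulating on the integrable system, but we do not prove that this set is dense.

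\medskip
The closest earlier result is OpenAI's theorem \cite{OAI} that the standard map has positive metric entropy at large parameters, made quantitative by Slijep\v cevi\'c \cite{Sl}. It concerns one explicit analytic family on the two-torus, far from integrable, which expands strongly on most of its phase space. Our chaotic zone is tiny. Moreover, for $m\ge2$ KAM tori do not enclose it. After a perturbation, its orbits can wander over the energy surface for an arbitrarily long time and return with their expanding and contracting directions exchanged. So we need a criterion that requires only an $L^1$ bound on such excursions. We also need a model whose entropy dominates the entropy of \emph{everything else} on the surface, a property that \cite{BT} and \cite{BCI} do not provide.

The criterion is proved in Section~\ref{s:crit}, and the model is built in Section~\ref{s:model}. Section~\ref{s:proof} combines them. A fuller plan is given in Section~\ref{s:plan}.

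\section{Acknowledgments}

The architecture of Section~\ref{s:crit} comes from \cite{OAI} and from the account of it in \cite{Sl}. This applies to measuring the shortfall from maximal growth, to the product estimate across a fast bridge, to testing cancellations at matched scales, and to telescoping a capped shortfall. No result of those papers is used. The test for cancellations and the summation over scales given here are different, because our maps have arbitrary dimension, finite smoothness and unbounded derivatives.

The periodic spot of Section~\ref{s:proof} is a variant of the one in \cite{BCI}, and the use of a minimum follows \cite{MM}. Amplifying small kicks by long passages is an idea from \cite{GTS,BT,BGH}. The planar flow of Section~\ref{s:model} is the cat's-eye flow of \cite{CS}.

\section{Preliminaries}\label{s:prelim}

\subsection{Sections and exponents}
A \emph{section} of an energy surface $M$ is a hypersurface in $M$ transverse to the flow. Sections and their Poincar\'e maps are symplectic, and the flux of the Liouville measure through a section is a constant multiple of its symplectic volume.

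For an invariant set $S$, let $\mathcal E(S)$ be the integral over $S$ of the top Lyapunov exponent $\lambda$. By Pesin's formula \cite{Pe}, the metric entropy of $M$ vanishes if and only if $\mathcal E(M)=0$. Return times are integrable by Kac's formula. Hence the exponents of a return map are positive multiples of the transverse exponents of the flow. If $S$ is the saturation of a section, then $\mathcal E(S)$ is the integral of the top exponent of the return map against the flux. Once the flux is normalized, $\mathcal E$ is therefore unaffected by changes of time.

The \emph{suspension} of a time-periodic Hamiltonian $F(t,\cdot)$ with $m$ degrees of freedom is the flow on the hypersurface $\{y=F\}$, where $-y$ is conjugate to $t$. If $F$ does not depend on $m-1$ angle variables, the linearized flow is block triangular, and its nonzero exponents are those of the reduced system with one degree of freedom. If $F$ is also autonomous, all exponents vanish almost everywhere.

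\subsection{KAM theory}\label{s:kam}
We use two standard forms of the KAM theorem \cite{Po,Sh,Bou}.

(K1) Suppose that in action-angle coordinates a part of $M$ is given by $I_0=-f(I_1,\dots,I_m)$, where $f$ has nondegenerate Hessian. Then for every Hamiltonian $C^\infty$-close to $H$, invariant tori have positive measure in the nearby energy surface.

(K2) Let $f$ be the time-one map of a Hamiltonian $\kappa P(\theta,I)$ on $\T\times[\frac12,4]$, followed by $(\theta,I)\mapsto(\theta+\varpi(I),I)$. Let $P$ range over a bounded subset of $C^\infty$, and let $\varpi'$ and $1/\varpi'$ be holomorphic and uniformly bounded on a fixed neighborhood of $[\frac12,4]$. Then, as $\kappa\to0$, all of $\T\times[\frac34,3]$ except a set of measure $O(\sqrt\kappa)$ is covered by invariant graphs over $\T$. Each has oscillation $O(\sqrt\kappa)$, and on it $f$ is smoothly conjugate to a rotation.

\subsection{The regularity radius}
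For a $C^4$ map $F$ with open domain, let $\rho_F(z)$ be the supremum of those $\rho\le\frac14$ for which $F$ is defined on $B(z,\rho)$ and $\|D^kF\|\le\rho^{-k}$ there for $1\le k\le4$. Extended by zero, $\rho_F$ is $1$-Lipschitz. The chain rule gives
\begin{equation}\label{e:comp}
\rho_{F_2\circ F_1}(z)\ge c\,\rho_{F_1}(z)\,\rho_{F_2}(F_1z),
\end{equation}
where $c$ depends only on the dimension.

Let $\Sigma\subset M$ be a section with coordinates $(\theta_i,Y_i)\in\T\times[-1,1]$, $1\le i\le m$, in which the symplectic form has constant coefficients. Put $X=\{|Y_i|<\frac12\text{ for all }i\}$ and normalize the flux through $X$ to be one. The first return map $R$ to $X$ is considered on the open set of points that return to $X$ before meeting $\partial X$. This set has full measure.

Extend $\Sigma$ to a hypersurface of $\Omega$ transverse to the flow. Sliding along its characteristics identifies $\Sigma$ symplectically with a section of the nearby energy surface of any $H'$ close to $H$. So $H'$ also defines a return map $R'$ of $X$. As $H'\to H$ in $C^5$, we have $R'\to R$ in $C^4$ on compact subsets of the domain of $R$. The next lemma controls the other returns.

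\begin{lemma}\label{l:transfer}
Let $S\subset M$ be the union of the orbits that miss $X$. If $H'$ is sufficiently $C^5$-close to $H$, then for every measurable $B\subset X$
$$
\int_B\log\frac1{\rho_{R'}}\le\int_B\log\frac1{\rho_R}+\mathcal E(S)+C,
$$
where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
Extend the identification of sections to the energy surfaces, so that the flow $\Phi^t$ of $H'$ acts on $M$. Put $\ell_T=T^{-1}(\log^+\|D\Phi^T\|+C)$. We claim that for a point $z$ with return time $t(z)$,
\begin{equation}\label{e:excursion}
\log\frac1{\rho_{R'}(z)}\le C_T+\int_0^{t(z)}\ell_T(\Phi^sz)\,ds+\sum_{z'}\log^+\frac1{\dist(z',\partial X)}.
\end{equation}
Here $z'$ runs over the intersections of the excursion with $\Sigma$, including its ends. The constant $C_T$ depends on $T$ and on $(H,\Sigma)$, but not on $H'$.

Cut the excursion into pieces of duration $T$ and two shorter end pieces. In normal charts magnified by a large factor depending on $T$, the map $\Phi^T$ has regularity radius at least $c/\max(1,\|D\Phi^T\|)$. Apply \eqref{e:comp}, undo the magnification once, and average over the position of the first cut. We find that all maps $\Phi^s$, $0\le s\le t(z)$, have regularity radius at least $\rho_0$ at $z$, where $\log(1/\rho_0)$ is bounded by the first two terms in \eqref{e:excursion}. An orbit starting within a small multiple of $\rho_0\min_{z'}\dist(z',\partial X)$ from $z$ shadows the excursion and meets $\overline X$ only at its ends. This proves the claim.

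For the flow of $H$, Kingman's theorem gives $T$ with $\int_S\ell_T<\mathcal E(S)+1$. Choose a finite union $X_0$ of closed cubes in the domain of $R$, so large that $C_T|X\setminus X_0|<1$ and the integral of $\ell_T$ outside the excursions from $X_0$ is less than $\mathcal E(S)+2$. For $H'$ close to $H$ the last inequality persists, and $\rho_{R'}\ge\rho_R/2$ on $X_0$. Now integrate \eqref{e:excursion} over $X\setminus X_0$. Distinct excursions are disjoint except at their ends. So the second term contributes at most $\mathcal E(S)+2$, and the third at most $2\int_\Sigma\log^+(1/\dist(\cdot,\partial X))\le C$.
\end{proof}

\subsection{Plan of the proof}\label{s:plan}
Up to a null set, $X$ is a torus $\T^{2m}$. We arrange that on most of $X$ the return map is a hyperbolic automorphism $A$ with a very large eigenvalue $K$, followed by a tiny piecewise affine map. The latter prevents orbits from undoing their past expansion. Proposition~\ref{p:crit} says that the exponents stay large, however the map is defined on the rest of $X$, as long as the integral of $\log(1/\rho)$ is small compared with $\log K$. Proposition~\ref{p:model} realizes such a return map near the identity, with $\mathcal E(S)\ll\log K$. By Lemma~\ref{l:transfer}, the hypothesis of Proposition~\ref{p:crit} then holds for all nearby Hamiltonians.

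\section{A criterion for nonzero exponents}\label{s:crit}

Let $A$ be the automorphism of $\T^{2m}$ acting on each pair of coordinates by
$$
(\theta_i,Y_i)\mapsto(-Y_i,\ \theta_i+NY_i),
$$
where $N$ is a large integer. Let $K^{\pm1}$, $K>1$, be its eigenvalues. In each plane choose a nearly orthonormal eigenbasis of determinant one, and declare it orthonormal. Then $A=\operatorname{diag}(K,K^{-1})$ with respect to a splitting of $\R^{2m}$ into a \emph{horizontal} and a \emph{vertical} $m$-plane.

Fix an integer $q\ge2$, and put $Q=100mq$ and $\sigma=K^{-2q}$. We allow any symplectic form
\begin{equation}\label{e:form}
\sum\alpha_i\,d\theta_i\wedge dY_i,\qquad K^{-q}\le\alpha_i\le1.
\end{equation}
Multiplying the $i$th pair of eigencoordinates by $\sqrt{\alpha_i}$ gives \emph{Darboux coordinates}. This change commutes with $A$ and has condition number at most $K^{q/2}$. We use it only where we say so.

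Divide $[-\frac12,\frac12]^{2m}$ into \emph{coarse} cubical cells of side $1/\ell_1$, and these into \emph{fine} cells of side $1/\ell_2$. The integers $\ell_1\ll\ell_2$ depend only on $m$ and are chosen in Step~4. Let $\nu$ be the dimension of the space of polynomials of degree at most $m$ on symmetric $m\times m$ matrices. Assign symmetric matrices $W_{\hat c}$ to the coarse cells and $W'_c$ to the fine cells, all of norm at most $\frac12$. Choose them generically, so that no nonzero polynomial of this space vanishes at $\nu$ of them. For a fine cell $c$ in a coarse cell $\hat c$, let $\Gamma_c$ be the linear symplectic map given in Darboux coordinates by
$$
\Gamma_c=\mat10{\sigma W'_c}1\mat1{\sigma W_{\hat c}}01 .
$$
In the original norm, $\|\Gamma_c-1\|\le2K^{-3}$.

A measure-preserving bijection $G$ between subsets of $\T^{2m}$ of full measure is \emph{$p$-admissible} if there is a measurable function $\tau\colon\T^{2m}\to[\log_K4,\infty]$ with $\int\tau\le p$ such that the following holds whenever $\tau(u)<\infty$.
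\begin{enumerate}
\item[(A1)] The maps $G$ on $B(u,K^{-\tau(u)})$ and $G^{-1}$ on $B(Gu,K^{-\tau(u)})$ are $C^4$ and symplectic. Their differentials and the inverses of these have norm at most $K^{\tau(u)}$. Their derivatives of orders $2,3,4$ have norm at most $K^{(2\tau(u)-1)Q}$.
\item[(A2)] The functions $\tau$ and $\tau\circ G^{-1}$ are $K^{\tau(u)}$-Lipschitz on the respective balls.
\item[(A3)] If $\tau(u)<1$, then $|Gu-u|\le K^{-2}$ and $\|DG(u)-\Gamma_c\|\le K^{-Q}$, where $c$ is the fine cell containing $u$.
\end{enumerate}

\begin{proposition}\label{p:crit}
For all $m$ and $q$ there is $p>0$ with the following property. If $N$ is sufficiently large and $G$ is $p$-admissible, then on a set of measure at least $\frac12$ the map $G\circ A$ has $m$ exponents $\ge\frac12\log K$ and $m$ exponents $\le-\frac12\log K$.
\end{proposition}

\subsection{Proof of Proposition \ref{p:crit}}
We choose small constants $\delta_0\gg\delta\gg\beta,\gamma\gg\kappa\gg\vt$, starting with $\delta_0\ll1/Q$. Then we choose a large integer $n_0$, then $p$, and finally let $K$ be large. The constants $C$ and $c$ may depend on the small constants already chosen, but never on $n_0$, $p$, $K$ or $G$. The symbol $\E$ denotes the average over the torus.

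\medskip
\textbf{Step 1. The deficit.}
Write an orbit as $u_{i+1}=Az_i$, $z_i=Gu_i$. Put $\tau_i=\tau(u_i)$, $B_i=DG(u_i)$, and
$$
M_{a,b}=\partial u_b/\partial z_a=AB_{b-1}A\cdots B_{a+1}A .
$$
Reversing time exchanges $u$ with $z$ and horizontal with vertical. We use the reversed form of every statement freely.

Intervals $I=[a,b]$ have integer endpoints, $|I|=b-a$, and $\tau(I)=\sum_{a<i<b}\tau_i$. The \emph{deficit} of $I$ is
$$
d(I)=d(a,b)=m|I|+(m+1)\tau(I)-\log_K\|\wm M_{a,b}\|,\qquad d(a,a)=0 .
$$
By (A1), $d(I)\ge\tau(I)$ and $d(a,b)\ge d(a,t)+d(t,b)$. Also, for $I\subset I'$,
\begin{equation}\label{e:ext}
d(I)\le d(I')\le d(I)+2m(|I'|-|I|)+3m\tau(I').
\end{equation}
We have $\|M_{a,b}^{\pm1}\|\le K^{|I|+\tau(I)}$ and $\det M_{a,b}=1$. Hence the $m$ largest singular values of $M_{a,b}$, and those of its inverse, lie in
\begin{equation}\label{e:sing}
[K^{|I|-d(I)},\ K^{|I|+d(I)}].
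\end{equation}
Finally,
\begin{equation}\label{e:short}
d(I)\le C|I|\,\tau(I).
\end{equation}
This is clear if $\tau(I)\ge1$. Otherwise each $B_i$ is close to the identity, so a narrow horizontal cone is invariant. In it, $AB_i$ multiplies $m$-volumes by at least $(K/4)^m$, which gives $d(I)\le(2m+1)\tau(I)$.

An orbit is \emph{$\delta$-fast from $t$ to $b$} if $d(t,s)\le\delta(s-t)$ for all $t<s\le b$, and similarly backwards. An interior time $t$ is a \emph{pivot} of $[a,b]$ if $\tau_t\le\delta$ and the orbit is $\delta$-fast from $t$ to both ends. The times that fail the forward condition are covered, greedily from the left, by disjoint intervals $[t,s)$ with $d(t,s)>\delta(s-t)$. This gives Pliss's estimate
\begin{equation}\label{e:pliss}
\#\{\text{interior times of $I$ that are not pivots}\}\le3d(I)/\delta .
\end{equation}

\textbf{Step 2. Frames along a fast orbit.}

\begin{lemma}\label{l:frames}
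Let an orbit be $\delta'$-fast from $0$ to $n$, where $\delta'\in\{\delta,\delta_0\}$. Let $E_i$ be the span of the $m$ most contracted singular directions of $M_{0,i}$, and let $O$ be a rotation taking the vertical plane to $E_n$. For $1\le i\le n$:
\begin{enumerate}
\item[(a)] every $m$-plane on which $M_{0,i}$ has norm at most $K^{-0.97i}$ is within $K^{-1.9i}$ of $E_n$;
\item[(b)] the matrices $C_i=M_{0,i}OA^{-i}$ satisfy $\|C_i^{\pm1}\|\le K^{16m\delta'i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i<n$ we have $\tau_i\le\delta'(i+1)$. A unit vector $v\in E_i$ satisfies $|M_{0,i+1}v|\le K^{1+\tau_i-(1-\delta')i}$. By \eqref{e:sing}, it is within $K^{-(2-5\delta')i}$ of $E_{i+1}$. Thus $\dist(E_i,E_n)\le2K^{-(2-5\delta')i}$, and (a) follows from \eqref{e:sing}. It also follows that $\|M_{0,i}|_{E_n}\|\le K^{-(1-7\delta')i}$. So $\|C_i\|\le K^{8\delta'i}$, and $\det C_i=1$ gives (b).
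\end{proof}

In particular, $E_n$ is within $K^{-1.9}$ of the vertical. So at a pivot $t$, the top input singular vector of $\wm M_{t,b}$ and the top output singular vector of $\wm M_{a,t}$ are both nearly horizontal. Since $B_t$ is close to the identity, $\|\wm M_{a,b}\|\ge\frac12\|\wm M_{a,t}\|\|\wm M_{t,b}\|$. Hence
\begin{equation}\label{e:add}
d(a,b)\le d(a,t)+d(t,b)+(m+2)\tau_t\qquad\text{if $t$ is a pivot of $[a,b]$.}
\end{equation}

\begin{lemma}\label{l:ldu}
Let $R_0,\dots,R_{j-1}$ be matrices, or matrix functions with a Banach algebra norm. If $\epsilon=\sum\|R_i\|$ is small, then
$$
A(1+R_{j-1})\cdots A(1+R_0)=\mat10{U_j}1\mat{P_j}00{P'_j}A^j\mat1{S_j}01 ,
$$
where $U_j$, $P_j-1$ and $P'_j-1$ are $O(\epsilon)$. Moreover $S_0=0$ and $\|S_{i+1}-S_i\|\le CK^{-2i}\|R_i\|$.
\end{lemma}

\begin{proof}
Gaussian elimination gives
$$
(1+R_i)\mat10{U_i}1=\mat10U1\mat P00{P'}\mat1V01 ,
$$
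where $U-U_i$, $P-1$, $P'-1$ and $V$ are $O(\|R_i\|)$. Then $U_{i+1}=K^{-2}U$, $P_{i+1}=PP_i$, $P'_{i+1}=P'P'_i$ and $S_{i+1}=S_i+K^{-2i}P_i^{-1}VP'_i$. The bounds follow by induction.
\end{proof}

In the setting of Lemma~\ref{l:frames}, let a second orbit satisfy $|\tilde u_k-u_k|\le K^{-k/10}$ for $1\le k<i$. It stays in the balls of (A1). With $1+R_k=C_k^{-1}B_k^{-1}\tilde B_kC_k$ we get
\begin{equation}\label{e:near}
\begin{gathered}
\tilde M_{0,i}=C_i\,A(1+R_{i-1})\cdots A(1+R_1)A\,O^{-1},\\
\|R_k\|\le K^{-Q+k/100}|\tilde u_k-u_k| ,
\end{gathered}
\end{equation}
so Lemma~\ref{l:ldu} applies with $R_0=0$.

\medskip
\textbf{Step 3. The ends of a fast interval are nearly independent.}

\begin{lemma}\label{l:bridge}
Let $n\ge n_0$. Let $f_-$ and $f_+$ be $[0,1]$-valued functions of the deficits of the subintervals of $[0,\beta n]$ and of $[n-\beta n,n]$, respectively. Assume that they are $2$-Lipschitz for the maximum norm. Then
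$$
\E\bigl(f_-f_+\mathbf 1_{d(0,n)\le\beta n}\bigr)\le C(\E f_-+2^{-n})(\E f_++2^{-n}).
$$
\end{lemma}

\begin{proof}
If $d(0,n)\le\beta n$, the middle third of $[0,n]$ contains at least $n/4$ pivots by \eqref{e:pliss}. So it suffices to prove the bound under the extra condition that a given time in the middle third is a pivot. Shift this time to $0$, so that the interval becomes $[-n_-,n_+]$. We lift all sets and functions to $\R^{2m}$.

Let $\mathcal Y$ be the set of points $z=z_0$ whose orbit is $\delta_0$-fast from $0$ to $n_+$. For $z\in\mathcal Y$, write $E_{n_+}=\{(s(z)\eta,\eta):\eta\in\R^m\}$. Then $\|s\|\le1/K$, and we claim that on $\mathcal Y$
\begin{equation}\label{e:lip}
\|s(z)-s(\tilde z)\|\le K^{-1/2}|z-\tilde z|+CK^{-1.9n_+}.
\end{equation}
We may assume that $r=|z-\tilde z|<1$. Let $i\le n_+$ be the largest integer with $r<K^{-1.2(i-1)}$. By induction, $|\tilde u_k-u_k|\le K^{1.01k}r\le K^{-k/10}$ for $k<i$. Now \eqref{e:near} and Lemma~\ref{l:ldu} give $\|S_i\|\le r/K$. They also show that $\tilde M_{0,i}$ has norm at most $K^{-0.97i}$ on $O\{(-S_i\eta,\eta)\}$. Lemma~\ref{l:frames}(a), applied to $\tilde z$, yields $\|s(z)-s(\tilde z)\|\le C(r/K+K^{-1.9i})$. Either $i=n_+$ or $r\ge K^{-1.2i}$, and \eqref{e:lip} follows.

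Apply McShane's extension formula to each entry of $s$, and truncate. This gives a matrix field $\hat s$ on $\R^{2m}$ of size $O(1/K)$, with Lipschitz constant $O(K^{-1/2})$, which is within $CK^{-1.9n_+}$ of $s$ on $\mathcal Y$. At points of $\mathcal Y$, the norm of $M_{0,k}$ on the graph of $\hat s$ is at most $K^{-0.8k}$ for $1\le k\le n_+$.

Fix a cube $\mathcal B\subset\R^{2m}$, with edges along the eigenbasis and of size depending only on $m$, that contains a fundamental domain. Let $z\in2\mathcal B$ be $\delta$-fast from $0$ to $n_+$, and let $(\xi,\eta)\in\mathcal B$. Move from $z$ tangentially to the graphs of $\hat s$, so that the vertical coordinate runs along a straight segment to $\eta$. Call the endpoint $h_+(z,\eta)$.

This curve stays in $\mathcal Y$. Indeed, as long as it does, its points satisfy
\begin{equation}\label{e:contract}
|\tilde u_k-u_k|\le K^{-0.7k},\qquad 1\le k\le n_+ .
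\end{equation}
Then (A2), \eqref{e:near} and Lemmas~\ref{l:frames}(b) and~\ref{l:ldu} give $\tilde d(0,i)\le C\delta i<\delta_0i$, with $C$ depending only on $m$. These strict inequalities are open and \eqref{e:contract} is closed, which proves the assertion.

Suppose also that $d(-n_-,n_+)\le\beta n$. On the last $\beta n$ steps we have $|\tilde u_k-u_k|\le K^{-n/7}$, so the products over subintervals differ by at most $nK^{CQ\beta n-n/7}$. The deficits of these subintervals thus differ by less than $2^{-n-1}$. Hence $f_+(z)\le f_+(h_+(z,\eta))+2^{-n}$.

Reversing time, we get $h_-(u,\xi)$ with the same property for $f_-$, regarded as a function of $u=u_0$. On $\{\tau\le\delta\}$ the map $u\mapsto Gu-u$ is $K^{-1}$-Lipschitz, by (A1) for nearby points and by (A3) for the others. Therefore
$$
(u,\xi,\eta)\mapsto\bigl(h_-(u,\xi),\,h_+(Gu,\eta)\bigr)
$$
differs from a permutation of the coordinates by a map with small Lipschitz constant. It is injective, with a Lipschitz inverse, and maps the relevant part of $\mathcal B\times\mathcal B$ into $2\mathcal B\times2\mathcal B$. A change of variables proves the lemma.
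\end{proof}

\textbf{Step 4. Two fast intervals rarely cancel.}
Call $I$ \emph{dense} if $d(I)\ge\delta|I|/6$. A dense interval $I=[a,b]$ is a \emph{collapse} if $d(a,t+1)+d(t,b)\le\gamma|I|$ for some $a\le t<b$. We first show that derivatives are nearly polynomial on a segment until its image reaches unit size.

\begin{lemma}\label{l:poly}
Let the orbit of $z$ be $\delta$-fast from $j$ back to $0$, and let $|M_{0,i}v|\le K^{0.9-0.99(j-i)}$ for $1\le i\le j$. Then the orbits of $z+tv$, $|t|\le1$, are defined up to $u_j(t)$. They satisfy $|u_i'|<1$ for $i<j$, $|u_j''|\le1/K$, and
$$
M_{0,j}(t)=\bigl(1+O(K^{4-Q})\bigr)\Pi(t),
$$
where $\Pi$ and $\Pi^{-1}$ are matrix polynomials of degree at most $2$.
\end{lemma}

\begin{proof}
Write $l=j-i$, and note that $\tau_i+\dots+\tau_{j-1}\le2\delta l$. We show by induction on $i$ that
$$
|u_i'|\le2K^{0.9-0.99l},\qquad|u_i^{(k)}|\le K^{-1-0.9kl}\quad(k=2,3).
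$$
The curve $u_1$ is affine. If the bounds hold for some $i<j$, then $u_i$ stays in the ball of (A1), and the chain rule gives
$$
|u_{i+1}^{(k)}|\le K^{1+\tau_i}|u_i^{(k)}|+K^{4+(2\tau_i-1)Q-0.93kl}\qquad(k=2,3).
$$
Summing this recursion from $1$ to $i$ gives the second bound at $i+1$. The first follows from it and the hypothesis.

The reversed Lemma~\ref{l:frames} provides a rotation $O$ and frames $C_i=M_{i,j}^{-1}OA^l$ with $\|C_i^{\pm1}\|\le K^{16m\delta l}$. With $1+R_i=C_i^{-1}B_i(t)B_i(0)^{-1}C_i$ we have
$$
M_{0,j}(t)=O\,A(1+R_{j-1})\cdots A(1+R_1)A\,C_0^{-1}.
$$
Here $R_i(0)=0$ and $|R_i^{(k)}|\le K^{3-Q-0.85kl}$ for $k=1,2,3$. Fix $i$, and apply Lemma~\ref{l:ldu} to $R_0,\dots,R_i$ in the algebra norm $\sum_{k\le3}K^{0.8kl}\sup|F^{(k)}|/k!$. In this norm $\epsilon\le K^{4-Q}$, so
$$
|(S_{i+1}-S_i)'''|\le CK^{4-Q-2i-2.4l}=CK^{4-Q-2j-0.4l}.
$$
Thus $S_j$ is within $K^{4-Q-2j}$ of its quadratic Taylor polynomial $S$. Take $\Pi=OA^j\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)C_0^{-1}$.
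\end{proof}

\begin{lemma}\label{l:collapse}
A given interval of length $n\ge n_0$ is a collapse with probability at most $e^{-cn}$.
\end{lemma}

\begin{proof}
At the cost of a factor $n$, we fix the time $t$ in the definition and shift it to $0$. Then $\tau([a,b])\le\gamma n$. Put $J=\lfloor\delta n/(120m)\rfloor$. By \eqref{e:ext}, a collapse is possible only if $b>2J$ and $1-a>2J$. In a fixed finite set of unit vectors we can always find $v$ with
$$
|M_{0,b}v|\ge c\|M_{0,b}\|,\qquad|M_{a,1}^{-1}Av|\ge c\|M_{a,1}^{-1}A\| .
$$
Fix $v$, and let $\mathcal F$ be the set of $z_0$ for which the collapse occurs and these inequalities hold. By Fubini's theorem it suffices to bound the measure of $\mathcal F$ in an arbitrary unit segment parallel to $v$.

\emph{Good scales.} For $z_0\in\mathcal F$ put $w_i=|M_{0,i}v|$. The numbers $1+\tau_i-\log_K(w_{i+1}/w_i)$ are nonnegative, and their sum is at most $C\gamma n$. So $|\log_Kw_j-j|\le C\gamma n$. By Pliss's argument, at least $99\%$ of the times $j\in[1,J]$ are pivots of $[0,b]$ and satisfy $w_i\le K^{-0.99(j-i)}w_j$ for all $1\le i<j$.

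Put $K_1=\lfloor K^{1/10}\rfloor$. Say that such a time $j$ \emph{matches} an integer $s$ if $1\le K_1^{-s}w_j<K^{0.9}$. Each of these times matches at least nine integers, and different times match different integers. The same holds backwards, for times $j'\in[1-J,0]$ and the vector $Av$ at $u_1$. Let $\mathcal F_s\subset\mathcal F$ be the set where $s$ is matched on both sides. Then each point of $\mathcal F$ lies in $\mathcal F_s$ for at least $5J$ values of $s\in[0,10J]$.

Divide the unit segment into pieces of length $K_1^{-s}$, called pieces of level $s$. We claim:

\smallskip
$(*)$ \emph{In a piece of level $s$, at most $1/16$ of the pieces of level $s+20$ meet $\mathcal F_s$.}
\smallskip

This implies the lemma. Each point of $\mathcal F$ has at least $J/4$ good values of $s$ in one residue class modulo $20$. There are at most $40\cdot2^{J/2}$ such sets of values, and by $(*)$ each accounts for measure at most $16^{-J/4}$.

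\emph{A polynomial relation.} Let the piece contain $z\in\mathcal F_s$, with matching times $j$ and $j'$. Parametrize it by $z+tK_1^{-s}v$, $|t|\le1$. By the bound $|u_i'|<1$ of Lemma~\ref{l:poly}, no other point of $\mathcal F_s$ in the piece has an earlier forward matching time. By symmetry, all these points have the same $j$, and likewise the same $j'$.

Put $M(t)=M_{j',j}(t)=M_{0,j}(t)A^{-1}M_{j',1}(t)$ and $\mathcal M=\max_{|t|\le1}\|\wm M(t)\|\ge1$. Lemma~\ref{l:poly}, used on both sides, gives a matrix polynomial $\Pi$ of degree at most $4$ with
$$
\|\wm M(t)-\wm\Pi(t)\|\le CK^{4-Q}\mathcal M .
$$
For symmetric $W$ and $W'$ define, in Darboux coordinates,
$$
\Psi(t,W,W')=\det\left[\begin{pmatrix}1&\sigma W\end{pmatrix}\Pi(t)\begin{pmatrix}1\\\sigma W'\end{pmatrix}\right].
$$
This polynomial is linear in $\wm\Pi$. Its degree is at most $4m$ in $t$, and at most $m$ in each of $W$ and $W'$. Let $\|\Psi\|$ be its maximum modulus for $|t|,\|W\|,\|W'\|\le1$.

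For a symplectic matrix, the norm of $\wm$ is attained on a pair of $m$-vectors that represent Lagrangian planes. Such an $m$-vector is a linear combination, with bounded coefficients, of the $m$-vectors of finitely many fixed graphs of symmetric matrices. Rescaling $W$ and $W'$ by $\sigma$ costs at most a factor $c\sigma^{2m}$. Applying this to $M(t)$, we obtain
\begin{equation}\label{e:lower}
\|\Psi\|\ge K^{-5mq}\mathcal M .
\end{equation}

Now let $t$ correspond to a point of $\mathcal F_s$. Let $\xi$ be the top input singular vector of $\wm M_{j,b}$, and $\zeta$ the top output singular vector of $\wm M_{a,j'}$. Then
$$
\|\wm M_{a,b}\|\ge\|\wm M_{j,b}\|\,\|\wm M_{a,j'}\|\,\bigl|\langle\xi,\wm(B_jM(t)B_{j'})\zeta\rangle\bigr| .
$$
The last factor is less than $K^{-Q}$, since otherwise $d(a,b)\le(m+2)\gamma n+2mJ+Q<\delta n/6$.

Because $j$ is a pivot, (A3) applies at the times $j,\dots,j+Q$. Apply Lemma~\ref{l:ldu} to $M_{j,j+Q}B_j$ in Darboux coordinates. The preimage of the vertical plane under this map is the kernel of $(1\ \ \sigma W)$, where $W=W_{\hat c}+O(1/K)$ and $\hat c$ is the coarse cell containing $u_j(t)$. The matrix $W$ is symmetric because this plane is Lagrangian. By Lemma~\ref{l:frames}(a), the plane is within $K^{-Q}$ of $B_j^{-1}(\xi^\perp)$, where $\xi^\perp$ is the most contracted $m$-plane of $M_{j,b}$.

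In the same way, the image under $B_{j'}$ of the plane of $\zeta$ is within $K^{-Q}$ of the graph of $\sigma W'$. Here $W'=W'_c+O(1/K)$ is symmetric and $c$ is the fine cell containing $u_{j'}(t)$. It follows that $|\Psi(t,W,W')|\le K^{-Q/2}\mathcal M$. By \eqref{e:lower},
\begin{equation}\label{e:relation}
|\Psi(t,W_{\hat c},W'_c)|\le CK^{-1}\|\Psi\| .
\end{equation}

\emph{Proof of $(*)$.} By the choice of the matrices, $\Psi(\cdot,W_{\hat c},\cdot)$ has norm comparable to $\|\Psi\|$ for all but at most $\nu$ coarse cells. For each of the remaining coarse cells, $\Psi(\cdot,W_{\hat c},W'_c)$ has norm comparable to $\|\Psi\|$ for all but at most $\nu$ fine cells. For a nonexceptional pair of cells, \eqref{e:relation} confines $t$ to boundedly many intervals of total length $O(K^{-1/(4m)})$.

The velocities of the curves $u_j(t)$ and $z_{j'}(t)$ are within $1/K$ of constant vectors with length in $[1,K^{0.9}]$. Such a curve spends a fraction at most $C/\ell$ of its time in a cube of side $2/\ell$ of the torus, where $C$ depends only on $m$. On a piece of level $s+20$ it moves by less than $1/K$. Also $|z_{j'}-u_{j'}|\le K^{-2}$ on $\mathcal F_s$. So the exceptional cells account for a fraction at most $C\nu/\ell_1+C\nu\ell_1^{2m}/\ell_2$ of the pieces. Choose $\ell_1$ and then $\ell_2$ to make this less than $1/32$. This proves $(*)$.
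\end{proof}

\textbf{Step 5. Paying for dense intervals.}
Put $L=\lceil10/\beta\rceil$, $\bar d(P)=d(P)/|P|$ and $\phi(x)=1-e^{-x}$. An interval $P$ whose length is a positive power of $L$ has $L$ equal \emph{children} $P_i$. Define
$$
\Delta(P)=\phi(\bar d(P))-\frac1L\sum_i\phi(\bar d(P_i)).
$$
Let $\psi(x,y)=\phi(x)+\phi'(x)(y-x)-\phi(y)\ge0$. This is bounded below by a positive constant when $x$ and $y$ are separated by a given nondegenerate interval. Since $d$ is superadditive,
\begin{equation}\label{e:breg}
\Delta(P)\ge\frac1L\sum_i\psi(\bar d(P),\bar d(P_i))\ge0 .
\end{equation}

Call $P$ \emph{linked} if there is an interval $P'$ of length $2|P|$, with endpoints congruent to those of $P$ modulo $|P|$, such that the convex hull $P''$ of $P\cup P'$ satisfies
$$
2/\beta\le|P''|/|P|\le2L/\kappa,\qquad d(P'')\le\beta|P''|,\qquad d(P')\ge\vt^2|P|/4 .
$$
Fix $n_1\ge n_0$ and put $e=\max_{n\le n_1}\E\,d(0,n)/n$. Give each time $t$ the mass
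$$
\mu_t=n_0\tau_t+\sum_P\Delta(P)+\sum_I|I| .
$$
The first sum is over linked intervals $P$ starting at $t$ with $n_0\le|P|\le n_1/2$. The second is over collapses $I$ starting at $t$ with $|I|\ge n_0$. Put $\mu([a,b])=\sum_{a\le t<b}\mu_t$.

By stationarity, the sum of $\E\Delta([0,L^k])$ over $L^k\le n_1$ telescopes and is at most $e$. Apply Lemma~\ref{l:bridge} to the functions $\Delta(P)$ and $\min(1,d(P')/|P|)$, for each of the boundedly many positions of $P'$. The second function has mean at most $2e$. Together with Lemma~\ref{l:collapse}, this gives
\begin{equation}\label{e:mass}
\E\mu_t\le n_0p+Ce^2+C/n_0 .
\end{equation}
The next two lemmas hold for each individual orbit.

\begin{lemma}\label{l:stop}
Let $P_0$ be linked, with $|P_0|\ge n_0$ and $\bar d(P_0)\ge\vt^2/2$. Suppose that one of its children has $\bar d\le\beta/16$. Then
$$
n_0\tau(P_0)+\sum|P|\Delta(P)\ge c|P_0|,
$$
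where the sum is over $P_0$ and its linked descendants of length at least $n_0$.
\end{lemma}

\begin{proof}
If $\bar d(P_0)>\beta/8$, then $\Delta(P_0)\ge c$ by \eqref{e:breg}. So let $\bar d(P_0)\le\beta/8$. Call $P$ \emph{calm} if $|P|\ge n_0$, $\bar d(P)\in[\vt^2/4,\beta/4]$ and $\Delta(P)<c_1$. By \eqref{e:breg}, we can choose $c_1$ so that all children of a calm interval have $\bar d\ge\vt^2/8$. Each child is then linked: take for $P'$ the two children at the farther end of the parent.

Starting from $P_0$, subdivide intervals for as long as they are calm. All intervals obtained are linked. Telescoping and superadditivity give
$$
\sum_{P\text{ calm}}|P|\Delta(P)\ge\sum_{P\text{ terminal}}|P|\,\psi(\bar d(P_0),\bar d(P)).
$$
This bounds the total length of the terminal intervals with $\bar d\notin[\vt^2/4,\beta/4]$. For any other terminal interval, either $|P|\ge n_0$ and $\Delta(P)\ge c_1$, or $|P|<n_0$ and $n_0\tau(P)\ge c|P|$ by \eqref{e:short}.
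\end{proof}

\begin{lemma}\label{l:dense}
Every dense interval $\mathcal I$ of length at most $n_1$ satisfies $\mu(\mathcal I)\ge c|\mathcal I|$.
\end{lemma}

\begin{proof}
By \eqref{e:short} and the definition of $\mu$, we may assume that $|\mathcal I|\ge n_0$ and $\tau(\mathcal I)\le\kappa|\mathcal I|$. Consider the subintervals $I\subset\mathcal I$, possibly of length zero, that are maximal under inclusion subject to $d(I)\le\vt|I|$. They cover the integer points of $\mathcal I$. Let $I^*$ be $I$ extended by $\lceil2\kappa|I|\rceil+1$ at both ends. Call $I$ \emph{inner} if $I^*\subset\mathcal I$. We claim that
\begin{equation}\label{e:inner}
\mu(I^*)\ge c|I^*|\qquad\text{for every inner }I .
\end{equation}

Write $I=[a,b]$ and $n=|I|$. By maximality, $d(I^*)>\vt|I^*|$. So \eqref{e:short} settles the case $n\le Ln_0/\kappa$. The case $\tau(I^*)\ge\vt n$ is trivial. In the remaining case, $d(I^*)\le\beta n$ by \eqref{e:ext}.

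Put $l=\lceil\vt n\rceil$ and $l'=\lceil30m\vt n/\delta\rceil$. Maximality and \eqref{e:ext} give
$$
\vt(n+l)<d(a,b+l)\le10m\vt n .
$$
By \eqref{e:pliss}, the interval $[a,b+l]$ has a pivot $t\in[b-l',b]$. Since $d(a,t)\le\vt n$, inequality \eqref{e:add} gives $d(t,b+l)\ge\vt l-1$. So $[b-l',b+l']$ has deficit at least $\vt^2n/2$. The same is true of $[a-l',a+l']$.

Let $h\in(\kappa n/L,\kappa n]$ be a power of $L$. Then $h\ge\max(4l',n_0)$. Consider the intervals $P_0=[t,t+h]$ with $b-3h/4\le t\le b-h/4$. Each contains $[b-l',b+l']$. Its first child lies in $I$, and so has $\bar d\le\vt L^2/\kappa\le\beta/16$. It is linked, by means of an interval $P'\supset[a-l',a+l']$, because then $I\subset P''\subset I^*$.

Sum Lemma~\ref{l:stop} over these intervals $P_0$, of which there are at least $h/3$. A given interval $P$ descends from at most $h/|P|$ of them. We get $h\mu(I^*)\ge ch^2$, which proves \eqref{e:inner}.

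If the inner intervals cover at least $\kappa|\mathcal I|$ integer points, choose a nonoverlapping subfamily of the $I^*$ that covers half of their union, and apply \eqref{e:inner}. Otherwise, let $t_1$ be the largest right endpoint of an $I$ whose $I^*$ leaves $\mathcal I$ on the left. Let $t_2$ be the smallest left endpoint of an $I$ whose $I^*$ leaves $\mathcal I$ on the right. Then $t_2-t_1\le\kappa|\mathcal I|+1$. Write $\mathcal I=[a,b]$ and $t=\min(t_1,b-1)$. By \eqref{e:ext},
$$
d(a,t+1)+d(t,b)\le20m\kappa|\mathcal I|\le\gamma|\mathcal I| .
$$
So $\mathcal I$ is a collapse, and $\mu(\mathcal I)\ge|\mathcal I|$.
\end{proof}

\textbf{Step 6. Conclusion.}
Let $n\le n_1$. Cut $[0,n]$ at a pivot, cut the parts at their own pivots, and continue until no pivot is left. Pieces of length one have zero deficit, and all other pieces are dense by \eqref{e:pliss}. Hence \eqref{e:add}, the bound $d(I)\le m|I|+(m+1)\tau(I)$ and Lemma~\ref{l:dense} give $d(0,n)\le C\mu([0,n])$. Take $p=n_0^{-2}$. By \eqref{e:mass},
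$$
e\le C_1(e^2+1/n_0),
$$
where $C_1$ does not depend on $n_0$ or $n_1$. So either $e\le2C_1/n_0$ or $e\ge1/(2C_1)$.

For $n_1=n_0$ we have $e\le C/n_0$ by \eqref{e:short}. When $n_1$ increases by one, $e$ increases by at most $C/n_0$, by \eqref{e:ext}. For large $n_0$, the first alternative therefore holds for all $n_1$, and $e\le\frac14$. By Fatou's lemma, $\liminf d(0,n)/n\le\frac12$ on a set of measure at least $\frac12$. Since $\tau$ is integrable, Oseledets' theorem and \eqref{e:sing} finish the proof of Proposition~\ref{p:crit}. \qed

\section{A model near the identity}\label{s:model}

For small $w>0$, let $\mathcal G_w\subset\T^{2m}$ be the union of the open cubes obtained by moving the walls of each fine cell inwards by $2w$.

\begin{proposition}\label{p:model}
Let $B\subset\R^{2m}$ be a ball, $r\ge1$ an integer, $q=10r^2$, and $p'>0$. There are arbitrarily $C^r$-small smooth $1$-periodic Hamiltonians, compactly supported in $B$, whose suspension has a section $\Sigma\supset X$ as in Lemma~\ref{l:transfer} with the following properties. They hold for some $w>0$ and some $N$, which can be taken arbitrarily large.
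\begin{enumerate}
\item The symplectic form on $\Sigma$ is proportional to a form \eqref{e:form}.
\item Near the closure of $\mathcal G_w$, the map $R\circ A^{-1}$ is $u\mapsto u_c+\Gamma_c(u-u_c)$, where $u_c$ is the center of the fine cell $c$ containing $u$.
\item $\displaystyle\int_{X\setminus A^{-1}\mathcal G_w}\log\frac K{\rho_R}+\mathcal E(S)\le p'\log K$, where $S$ consists of the orbits that miss $X$.
\end{enumerate}
\end{proposition}

The construction sends a thin stream alternately through \emph{gates}, where it is kicked, and \emph{lakes}, where it is wide and slow and can be twisted strongly. Saddles keep the neighboring orbits from visiting both. Those neighbors that are kicked still acquire some entropy, which we bound first.

\begin{lemma}\label{l:twist}
For the maps in \textup{(K2)}, $\int_{\T\times[1,2]}\lambda=o(\kappa)$ uniformly as $\kappa\to0$.
\end{lemma}

\begin{proof}
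By (K2), $\lambda=0$ outside a set of measure $O(\sqrt\kappa)$, and $I$ varies by $O(\sqrt\kappa)$ along each orbit. Put $I=I_0+\sqrt\kappa\,s$. For bounded $s$, up to an error $O(\kappa)$ in $C^1$, the map is
$$
(\theta,s)\mapsto\bigl(\theta+\varpi(I_0)+\sqrt\kappa\,\varpi'(I_0)s,\ \ s-\sqrt\kappa\,P_\theta(\theta,I_0)\bigr).
$$
Fix a large integer $n$. Suppose first that an orbit starts at a level $I_0$ with $\dist(k\varpi(I_0),\Z)\ge n\sqrt\kappa$ for $1\le k\le n$. Truncating Fourier series at order $n$, we find $v$ with $\|v\|_{C^1}\le C/n$ and
$$
v(\theta+\varpi(I_0))-v(\theta)=-\sqrt\kappa\,P_{\theta\theta}(\theta,I_0)+O(\sqrt\kappa/n).
$$
Conjugation by $\left(\begin{smallmatrix}1&0\\v&1\end{smallmatrix}\right)$ turns $Df$ into $1+\sqrt\kappa\left(\begin{smallmatrix}0&\varpi'(I_0)\\0&0\end{smallmatrix}\right)+O(\sqrt\kappa/n)$. Rescaling the second coordinate by $\sqrt n$ gives $\lambda\le C\sqrt{\kappa/n}$. So these orbits contribute at most $C\kappa/\sqrt n$.

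The other orbits lie in $O_n(1)$ strips $|s|\le C_n$, each centered at a level with $k\varpi(I_0)\in\Z$ for some $k\le n$. Take any sequence $\kappa\to0$, and pass to a subsequence along which the data converge. Then $f^{k\lfloor T/(k\sqrt\kappa)\rfloor}$ converges in $C^1$ on the strip to the time-$T$ map $\Phi^T$ of an autonomous Hamiltonian $\varpi's^2/2+\bar P(\theta)$. By subadditivity, the orbits contained in the strip contribute at most
$$
\kappa\Bigl(\frac1T\int_{|s|\le C_n}\log\|D\Phi^T\|\,d\theta\,ds+o(1)\Bigr).
$$
The exponents of $\Phi^T$ vanish almost everywhere. Let $T\to\infty$, and then $n\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{p:model}}
We fix small numbers $w$ and $t_0$, and then let a parameter $\ep$ tend to zero. Put
$$
a=\ep^{1/(2r)},\qquad N=\lfloor a^{-1/2}\rfloor,\qquad\text{so that}\quad\log K\sim\frac1{4r}\log\frac1\ep .
$$
In this proof $C$ depends only on $m$, while $C_*$ and the word ``bounded'' allow dependence on everything but $\ep$. Let $\chi$ be a smooth even function that equals $1$ on $[-1,1]$, is supported in $(-2,2)$, and is nonincreasing on $[0,\infty)$.

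\medskip
\textbf{Step 1. The stream.}
On the cylinder $(\xi,\zeta)\in(\R/8\pi\Z)\times\R$ consider
$$
h=(1+\mu)\sin\zeta+\sin\xi,\qquad\mu=Y_*\ep,
$$
where the constant $Y_*$ is chosen in Step~3. The saddles have the values $\pm\mu$. The \emph{stream} $\{|h|<\mu,\ |\zeta|<\pi/2\}$ consists of closed curves that go around the cylinder and pass near the four points $(2\pi j,0)$. A level curve with $|h|>\mu$ that passes near $(2\pi j,0)$ is closed and lies in $\{|\xi-2\pi j|,|\zeta|<3\pi/2\}$. So it stays away from the other three points.

Around each of the four points take a small box $|x|,|\eta|\le2c_0$, in symplectic coordinates with $\eta=h$ that depend smoothly on $\mu$. Call the boxes alternately gates and lakes. In each lake replace $h$ by
$$
\eta\bigl(1-(1-v)\chi(x/c_0)\chi(\eta/c_0)\bigr),\qquad v=2\mu/c_0 .
$$
This is increasing in $\eta$, so the topology of the level curves is unchanged. For $|x|\le c_0$ the stream now fills $|\eta|<c_0/2$, where $h=v\eta$. All of its orbits take the same time to cross the lake.

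By the usual computation in Morse coordinates at the saddles, the travel time from a box to the next box that is met, on the level $h=y$, is
\begin{equation}\label{e:time}
-a_+(y,\mu)\log|y-\mu|-a_-(y,\mu)\log|y+\mu|+a_0(y,\mu).
\end{equation}
The coefficients are analytic near the origin, and $a_\pm(0,0)>0$.

Cut $h$ off outside $|\zeta|\le2\pi$, and embed its support in the plane preserving area. Put $F=h\,\chi(|z|^2)$, where $z\in\R^{2m-2}$; for $m=1$ the variable $z$ is absent. As $\ep\to0$, $F$ converges in $C^\infty$ to a function that does not depend on $w$ or $t_0$. We will change $F$ by $t_0$-periodic terms that tend to zero in $C^r$. A fixed homothety brings the support into $B$. Rescaling the period to one multiplies the Hamiltonian by $t_0$, and so makes it as small as required.

\medskip
\textbf{Step 2. Inserting maps.}
In the central part of a box we have $F=v\eta$, with $v=1$ for a gate. Orbits are the characteristics of $\eta\,dx-y\,dt+\lambda_z$ on the hypersurface $\eta=y/v$, where $\lambda_z$ is a primitive of the symplectic form in $z$. Put $t'=t-x/v$, and replace this hypersurface by
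\begin{equation}\label{e:insert}
\eta=y/v-\mathcal L(x,t',y,z).
\end{equation}
The form becomes $-y\,dt'+\lambda_z-\mathcal L\,dx$. So $(t',y,z)$ now evolves under the Hamiltonian $\mathcal L$, with $x$ as time. Solving \eqref{e:insert} for $y$ defines the new $F$. We say that the resulting map has been \emph{inserted}. Several maps can be inserted one after another.

On the sections $\{x=\text{const}\}$ use the coordinates $\theta_1=t'/t_0$, $Y_1=y/\ep$ and $Z=(Z_2,\dots,Z_m)=z/\sqrt a$. For $i\ge2$, let $\theta_i\in\T$ be the suitably oriented polar angle of $Z_i\in\R^2$, and let $Y_i=\pi|Z_i|^2-2$. The symplectic form is $\sum a_i\,d\theta_i\wedge dY_i$, with $a_1=t_0\ep$ and $a_i=a$ for $i\ge2$. Take for $\Sigma$ the set $\{|Y_i|\le1\}$ at the middle of one lake. This gives (1).

The following insertions change $F$ by $o(1)$ in $C^r$.
\begin{itemize}
\item In a lake: any $\mathcal L(x,Y_1,Z)$ that is supported in $|Y_1|<Y_*$ and a bounded range of $Z$, and has all derivatives $O(aN)$ in these variables. Indeed $aN\to0$, so \eqref{e:insert} defines $Y_1$ as a function of $(x,\eta,Z)$ with bounded derivatives. The change of $F=\ep Y_1$ is $O(\ep a^{-r/2})$.
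\item In a gate: $\ep$ times a fixed compactly supported function of $(x,\theta_1,y/a,Z)$. The change is $O(\ep a^{-r})$.
\item In a lake: any $\mathcal L$ that is supported over $X$ and has all derivatives $O(\sigma)$ in $(x,\theta_1,Y_1,Z)$. The change is $O(\sigma\ep^{-r})$, and $\sigma\sim\ep^{5r}$.
\end{itemize}

\textbf{Step 3. One round.}
We have $A=\mathsf J\mathsf T$, where $\mathsf T(\theta,Y)=(\theta+NY,Y)$ and $\mathsf J(\theta,Y)=(-Y,\theta)$ in each plane. Let $\mathcal C=[-\frac12+w,\frac12-w]^{2m}$. Let $\chi_w$ be supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac12+w,\frac12-w]$.

Just after $\Sigma$ insert the time-one map of $\frac N2\bigl(\sum a_iY_i^2\bigr)\prod\chi_w(Y_i)$. It agrees with $\mathsf T$ on $\mathsf T^{-1}\mathcal C$.

Next insert a map that acts on $\mathcal C$ by $\mathsf J$ in the planes $i\ge2$. To construct it, consider the area enclosed by the level curves of $\cos\pi\theta\cos\pi Y$ in the open square. Its Hamiltonian flow is periodic and commutes with $\mathsf J$, so it reaches $\mathsf J^{\pm1}$ after a quarter of the period. Cut off the product of these isotopies outside a compact set containing the track of the relevant cube, and multiply its Hamiltonian by $a\chi_w(Y_1)$.

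Let $f_1$ be the composition of these two maps. It is compactly supported in $X$, and its $C^4$ norm is at most $C_*/\ep$.

In the first plane we use kicks. Let $\psi$ be a smooth odd $1$-periodic function with $|\psi|\le\frac12$ and $\psi(\theta)=\theta$ for $|\theta|\le\frac12-w$. Let $\alpha_*$ be the golden mean, and let $\varphi$ be a smooth periodic solution of $\varphi(\theta+\alpha_*)-\varphi(\theta)=2\psi(\theta)$. Put $Y_*=2\max|\varphi|+10$. Choose compactly supported cutoff functions $\chi_1,\chi_2$ of $|Z|^2$, with $\chi_1=1$ on $\Sigma$ and $\chi_2=1$ near the support of $\chi_1$.

A \emph{twist} is the time-one map of $a_1g(Y_1)\chi_k$, with $g$ bounded in $C^\infty$ and $k\in\{1,2\}$. It adds $\chi_kg'(Y_1)$ to $\theta_1$. By \eqref{e:time}, the travel times have bounded $Y_1$-derivatives for $|Y_1|\le Y_*-1$. So twists with $k=2$ at both ends of each lake can cancel their effect on $\theta_1$ in this range. We cancel them all, except that we leave the constant rotation by $\alpha_*$ on the last leg before $\Sigma$. Then we insert the following maps.
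\begin{itemize}
\item In each gate, the map generated by $a_1\chi(y/a)\chi_1$ times a primitive of $-\psi(\theta_1)$. For $|y|<a/2$ it adds $\chi_1\psi(\theta_1)$ to $Y_1$.
\item In the lake that does not contain $\Sigma$, a twist with $k=1$, supported in $|Y_1|<2$, with $g'=-Y_1$ on $[-1,1]$.
\item Before $\Sigma$, a twist with $k=1$, supported in $|Y_1|<2$, with $g'=-\alpha_*$ on $[-1,1]$.
\item Just before $\Sigma$, a map $\Gamma$ generated by cutting off a quadratic Hamiltonian in each fine cell. It equals $u\mapsto u_c+\Gamma_c(u-u_c)$ near $\overline{\mathcal G_w}$.
\end{itemize}
On $\mathcal C$, the two kicks and the twist between them act on the first plane by
$$
(\theta,Y)\mapsto(\theta,Y+\theta)\mapsto(-Y,Y+\theta)\mapsto(-Y,\theta).
$$
So one full round equals $\Gamma\circ A$ on $A^{-1}\mathcal C$. This gives (2).

Write the round as $f_2\circ f_1$. The map $f_2$ is bounded in $C^4$ near
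$$
\mathcal D=\{\,|Y_1-\chi_1\varphi(\theta_1)|\le\max|\varphi|+4,\ Z\in\operatorname{supp}\chi_1\}\supset\Sigma .
$$
Near $\partial\mathcal D$ it preserves $|Z|$, and on $\partial\mathcal D$ it acts by $(\theta_1,Y_1)\mapsto(\theta_1+\alpha_*,Y_1+2\chi_1\psi(\theta_1))$. So it preserves $\mathcal D$.

The return map $R$ is $f_1$ followed by the first return of $f_2$ to $X$. By \eqref{e:comp}, $\log(1/\rho_R)$ is at most $\log(C_*/\ep)$ plus the sum of $\log(C_*/\dist(z',\partial X))$ over the points $z'$ of this $f_2$-excursion and the initial point. By Kac's formula, the integral of the sum is at most $3\int_{\mathcal D}\log(C_*/\dist(\cdot,\partial X))$, which is bounded. Therefore
\begin{equation}\label{e:inside}
\int_{X\setminus A^{-1}\mathcal G_w}\log\frac K{\rho_R}\le Cw\log\frac1\ep+C_* .
\end{equation}

\textbf{Step 4. The entropy outside.}
An orbit that misses $X$ is unaffected by $f_1$ and $\Gamma$. So $\mathcal E(S)$ is at most the integrated exponent of the system in which these two maps are omitted. That system depends on $z$ only through $|z|^2$, and it is autonomous where $\chi_1=0$. It is thus enough to bound the integrated exponent of the planar system for each fixed $Z\in\operatorname{supp}\chi_1$, uniformly in $Z$. Almost every orbit that is not kicked infinitely often has zero exponents. So we consider the return map to the entrances of the two gates, with the measure $d\theta_1\,dY_1$.

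On the levels $|y|>\mu$, an orbit returns to the same gate and meets no lake. Put $y=\pm2^k\ep I$, where $k\ge k_0$ is large and $2^k\ep\le2a$. By \eqref{e:time}, the return map has the form (K2) in the variables $(\theta_1,I)$, with $\kappa=2^{-k}$. By Lemma~\ref{l:twist}, the annulus $1\le I\le2$ contributes $2^k\,o(2^{-k})$, which tends to zero as $k\to\infty$. There are $O(\log\frac1\ep)$ such annuli, so together they contribute $o(\log\frac1\ep)$.

The remaining kicked orbits are confined by invariant circles to $|Y_1|\le2^{k_0+1}$. There the return map has derivative at most $C_*(1+1/\dist(Y_1,\pm Y_*))$, with $Y_1$ evaluated after the kick. The logarithm of this has bounded integral. Hence $\mathcal E(S)=o(\log\frac1\ep)$. Together with \eqref{e:inside} this gives (3), if $w$ is small in terms of $m$, $r$ and $p'$. \qed

\section{Proof of Theorems \ref{t:generic} and \ref{t:local}}\label{s:proof}

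We start with Theorem~\ref{t:local}. Fix $r$; it suffices to make the perturbation small in $C^r$. In action-angle coordinates $(\varphi_0,\varphi;I_0,I)$ near $\mathcal T=\{I_0=0,\,I=0\}$, the surface $M$ is a graph $I_0=-f(I)$. Up to a change of time, its flow is the suspension of $f$, with time $\varphi_0$. Any small compactly supported change of $f$, depending on $(\varphi_0,\varphi,I)$, is induced by a small change of $H$ supported near $\mathcal T$: compose $H$ with a diffeomorphism close to the identity that takes the new graph to the old one.

Perturb $f$ so that $\nabla f(0)$ is rational. After an integral linear change of the action-angle coordinates, $\nabla f(0)=0$. Perturb again so that all leading principal minors of the Hessian at $0$ are nonzero. Later changes are made in a smaller neighborhood of $I=0$. So (K1) applies to the final Hamiltonian.

\begin{lemma}\label{l:spot}
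There is a $C^\infty$-small autonomous perturbation of $f$, supported near $I=0$, whose exponents vanish almost everywhere and whose time-one map has finite order on a nonempty invariant open set.
\end{lemma}

\begin{proof}
By the Morse lemma with parameters, $f=\pm y_1^2+f_2(I_2,\dots,I_m)$, where $(y_1,I_2,\dots,I_m)$ are new actions. The function $f_2$ satisfies the same hypotheses as $f$. For small $\varphi_1$, this change of actions lifts to a symplectic change of coordinates. The variable conjugate to $y_1$ is $x_1=\varphi_1/(\partial y_1/\partial I_1)$, and the other conjugate variables are still angles.

Add $\pm\nu_1^2x_1^2$ to $f$, multiplied by a cutoff function of $(\varphi_1,I)$, where $\pi/\nu_1$ is a large integer. The result does not depend on $m-1$ of the angles, so its exponents vanish almost everywhere. On a smaller invariant region it equals $\pm(y_1^2+\nu_1^2x_1^2)+f_2$.

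Repeat the construction for $f_2$ inside this region, with an additional cutoff that depends on $y_1^2+\nu_1^2x_1^2$. There are again $m-1$ cyclic angles in the region, and the flow outside it is unchanged. After $m$ steps, the time-one map is a product of rational rotations on a polydisc.
\end{proof}

Keep the notation $f$ for the new function, and let $\phi^t$ be its flow. Choose a small ball $B$ on which some power of $\phi^1$ is the identity, and whose earlier images are disjoint from it. Let $p$ be given by Proposition~\ref{p:crit} for $q=10r^2$. Let $F_t$ be given by Proposition~\ref{p:model}, with $p'\ll p$ and $N$ large. Reparametrize its isotopy so that $F_t$ vanishes for $t$ near $0$ and $1$, and replace $f$ by $f+F_t\circ\phi^{-t}$, where $t=\varphi_0\in[0,1]$.

The return map to $B$ is now the period map of $F$, and the orbits that miss $B$ are unchanged. Let $H_1$ be the resulting Hamiltonian. Its energy surface has a section with properties (1)--(3) of Proposition~\ref{p:model}, where $S$ now consists of all orbits on the surface that miss $X$.

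Let $H'$ be $C^5$-close to $H_1$, with return map $R'$. We check that $G=R'\circ A^{-1}$ is $p$-admissible. By (2), on $\overline{\mathcal G_w}$ it is as $C^4$-close as we wish to the prescribed affine maps. Put
$$
\rho=\min\bigl\{\rho_G,\ \max\{K^{-1},\dist(\cdot,\T^{2m}\setminus\mathcal G_w)\}\bigr\},\qquad\tau=C_0\log_K(C_0/\rho),
$$
where $C_0$ is a large constant depending only on $m$.

The function $\rho$ is $1$-Lipschitz, and $\|DG^{-1}\|\le\|DG\|^{2m-1}$. By the inverse function theorem, all the derivatives in (A1) and the Lipschitz constants in (A2) are therefore at most $K^{\tau(u)}$. This is enough when $\tau(u)\ge1$. If $\tau(u)<1$, then $\rho(u)>1/K$ and $B(u,\rho(u))\subset\mathcal G_w$. Closeness to the affine maps then gives (A3) and the rest of (A1).

On $\mathcal G_w$ we have $\rho\ge c\dist(\cdot,\partial\mathcal G_w)$, so the integral of $\log(1/\rho)$ over this set is at most $C$. Elsewhere $\rho(Az)\ge c\rho_{R'}(z)/K$ by \eqref{e:comp}. Lemma~\ref{l:transfer} and (3) give
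$$
\int\tau\le C\,(p'+1/\log K)\le p,
$$
where $C$ depends only on $m$. By Proposition~\ref{p:crit}, $R'$ has $m$ positive and $m$ negative exponents on a set of positive measure. So the energy surface of $H'$ is chaotic. This proves Theorem~\ref{t:local}. \qed

\medskip
We turn to Theorem~\ref{t:generic}. It suffices to find a nonempty open set of Hamiltonians with the stated properties in any $C^r$ neighborhood of a given $H$. After a small perturbation, $H$ has a nondegenerate minimum with rationally independent frequencies. By the Birkhoff normal form, there are symplectic coordinates $x$ centered at this minimum in which $H$ is a polynomial in the actions plus a remainder $O(|x|^{r+1})$.

Cut the remainder off so that it vanishes on a ball of small radius $s$. This changes $H$ by $O(s)$ in $C^r$. The energy surfaces inside that ball are spheres, filled up to a null set by Liouville tori, and so they have zero entropy. Apply the proof of Theorem~\ref{t:local} to one of them. The surface obtained is robustly chaotic, and by (K1) it carries a positive measure set of KAM tori. Both properties persist on a $C^\infty$ neighborhood of the perturbed Hamiltonian.

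Finally, a Hamiltonian with a robustly chaotic surface has chaotic surfaces for an interval of energies. So its top exponent is positive on a set of positive symplectic volume, and Pesin's formula gives positive metric entropy. \qed

\section{Some open problems}

\begin{enumerate}
\item Let $m\ge2$. Is a prescribed energy surface of a generic nearly integrable system chaotic? Our argument needs the rest of the surface to have much less entropy than the model, and this is why we work near a minimum.
\item Does Theorem~\ref{t:generic} hold in the real-analytic topology, or for mechanical systems in which only the potential is varied? Openness carries over to both settings, but our proof of density does not.
\item In a typical one-parameter family of Hamiltonians, is the metric entropy positive for almost every value of the parameter?
\end{enumerate}

\end{document}
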